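\documentclass[11pt,letterpaper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OK}{\mathbb{Z}_{\KK}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}

\title{Tight Exponents for Hypergraphs without\\ $(9,6)$-Configurations or without Short Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

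\begin{document}
\maketitle

\begin{abstract}
The Brown--Erd\H{o}s--S\'os problem asks how many edges an $r$-uniform hypergraph on $n$ vertices can have if no $e$ edges span at most $(r-2)e+3$ vertices. Alon and Shapira conjectured that the answer is always at least $n^{2-o(1)}$. This was known for $e\in\{3,4,5,7,8\}$. The case $e=6$ was open even for triple systems, where the obstacle is the $3\times3$ grid.

We prove the conjectured lower bound for $e=6$ and every $r\geq3$. In particular, there are linear triple systems with $n^{2-o(1)}$ edges that contain neither a triangle nor a grid, which settles the case left open by F\"uredi and Ruszink\'o. For triple systems, the same construction gives the conjectured bound for all $e\leq 11$ at once.

We also show that, for every $r\geq3$, the largest $r$-uniform hypergraph of girth at least five has $n^{3/2-o(1)}$ edges. Previously this had been proved for $r\leq6$.

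Both constructions resemble the way in which Dudek, Gawrychowski and Starikovskaya removed unwanted solutions from instances of 3LDT. An algebraic encoding forces every unwanted configuration to satisfy one of a few linear equations, and a Behrend partition eliminates these equations.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A classical problem of Brown, Erd\H{o}s and S\'os~\cite{BES73} is to estimate $f_r(n,v,e)$, the largest number of edges in an $r$-uniform hypergraph on $n$ vertices in which any $e$ edges span more than $v$ vertices. They showed that $f_r(n,(r-2)e+2,e)=\Theta(n^2)$. Allowing one more vertex makes the problem much harder. Ruzsa and Szemer\'edi~\cite{RS78} proved that $f_3(n,6,3)$ is $o(n^2)$, but at least $n^{2-o(1)}$. Their lower bound comes from the progression-free sets of Behrend~\cite{Behrend46}. Erd\H{o}s, Frankl and R\"odl~\cite{EFR86} extended both bounds to every $r$. The same behavior is conjectured for any number of edges, that is,
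\begin{equation}\label{eq:conjecture}
n^{2-o(1)}\leq f_r(n,(r-2)e+3,e)=o(n^2)\qquad\text{for all } r,e\geq3.
\end{equation}
The upper bound is known as the Brown--Erd\H{o}s--S\'os conjecture. The lower bound is part of a conjecture of Alon and Shapira~\cite{AS06}. Since $\Oh(n^2)$ is a trivial upper bound, it is the lower bound that decides the exponent.

Ge and Shangguan~\cite{GeS21} proved the lower bound for $e\in\{4,5,7,8\}$ and every $r$. For the missing value $e=6$, the best bound that we are aware of is the probabilistic $\Omega(n^{9/5})$ from~\cite{BES73}, improved by a polylogarithmic factor by Shangguan and Tamo~\cite{ST20}.

The difficulty is caused by a single configuration. An \emph{$r\times r$ grid} consists of the $r$ rows and the $r$ columns of a square array of vertices, so a $3\times3$ grid has six edges on nine vertices. F\"uredi and Ruszink\'o~\cite{FR13} constructed linear $r$-uniform hypergraphs with $n^{2-o(1)}$ edges, no triangle and no $r\times r$ grid for every $r\geq4$, and left the case $r=3$ open. Later, Gishboliner and Shapira~\cite{GiS22} found grid-free linear triple systems with $\Omega(n^2)$ edges. By the Ruzsa--Szemer\'edi theorem, such systems must contain triangles.

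\begin{question}\label{q:six}
Is $f_3(n,9,6)=n^{2-o(1)}$? Can a linear triple system with that many edges avoid both triangles and grids?
\end{question}

The Ruzsa--Szemer\'edi problem can also be read as a question about hypergraphs of girth at least four. For girth at least five, the number of edges is $\Oh(n^{3/2})$, and Lazebnik and Verstra\"ete~\cite{LV03} attained this order for $r=3$. Timmons and Verstra\"ete~\cite{TV15} stated without proof that a method of Ruzsa~\cite{Ruzsa93} gives $n^{3/2-o(1)}$ edges for every $r$. However, Haymaker, Tait and Timmons~\cite{HTT24} identified an obstacle to that argument. They overcame it for $r\in\{4,5,6\}$, and obtained a polynomially weaker bound for larger $r$ from coding theory.

\begin{question}\label{q:girth}
Are there $r$-uniform hypergraphs of girth at least five with $n^{3/2-o(1)}$ edges for every $r$?
\end{question}

In this work, we answer both questions affirmatively. Our constructions share their use of Behrend sets with the reduction of Dudek, Gawrychowski and Starikovskaya~\cite{DGS20} from 3-partite to 1-partite linear degeneracy testing (3LDT). They first choose an encoding that excludes as many types of unwanted solutions as possible. The surviving solutions satisfy a fixed translation-invariant equation, and disappear once the input is split into a few Behrend sets. Grids and $4$-cycles do not in general give equations that Behrend's argument can handle, so our task is to find encodings under which they do. The precise statements are in Section~\ref{sec:overview}.

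\paragraph{Related work.}
Janzer, Methuku, Milojevi\'c and Sudakov~\cite{JMMS25} showed that a polynomial saving over $n^2$ does occur for triple systems if $e+3$ is replaced by $e+\lfloor\log_2e\rfloor+38$. Conlon, Fox, Sudakov and Zhao~\cite{CFSZ21} proved that, for $r\geq3$, girth at least six forces $o(n^{3/2})$ edges.

Dense $r$-partite hypergraphs without rainbow cycles of length three and four were constructed by Ge and Shangguan~\cite{GeS21}, who also singled out the grid as the obstacle for $e=6$. Wei, Zhang and Ge~\cite{WZG} treated longer rainbow cycles. We need such a hypergraph as a building block, and give a short construction of one that lives in a finite field.

In fine-grained complexity, Radoszewski et al.~\cite{RRSWZ21} applied the partition from~\cite{DGS20} to string problems. Jin and Xu~\cite{JinX23} developed a substitute for it for equations in four variables. The results below are unconditional and do not involve any hardness assumption.

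\section{Technical overview}\label{sec:overview}

Throughout the paper $r\geq3$ is fixed, $n$ is sufficiently large, and hidden constants may depend on $r$. Logarithms are in base $2$, and $[k]=\{1,\ldots,k\}$.

\paragraph{Formal definitions.}
A \emph{cycle} of length $\ell\geq2$ consists of distinct edges $E_1,\ldots,E_\ell$ and distinct vertices $v_1,\ldots,v_\ell$ with $v_j\in E_j\cap E_{j+1}$, where indices are taken modulo $\ell$. A hypergraph is \emph{linear} if it has no cycle of length $2$. A cycle of length $3$ is a \emph{triangle}. The \emph{girth} is the length of a shortest cycle.

All our hypergraphs are $r$-partite: every vertex has a \emph{color} in $[r]$, and every edge has one vertex of each color. Consecutive vertices of a cycle therefore have different colors. A cycle is \emph{rainbow} if $v_1,\ldots,v_\ell$ have pairwise different colors. Cycles of length $2$ and $3$ are always rainbow.

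\begin{definition}
A family of $e\geq3$ edges of an $r$-uniform hypergraph is \emph{dense} if it spans at most $(r-2)e+3$ vertices.
\end{definition}

\paragraph{Our contribution.}
Our first result answers Question~\ref{q:six} in every uniformity.

\begin{theorem}\label{thm:six}
For every $r\geq3$, there is a linear $r$-uniform hypergraph with at most $n$ vertices and at least $n^2/2^{\Oh((\log n)^{2/3})}$ edges that has no dense family of $3$, $4$, $5$ or $6$ edges.
\end{theorem}

For triple systems, we show that the same hypergraph avoids larger families as well.

\begin{theorem}\label{thm:eleven}
For $r=3$, the hypergraph constructed for Theorem~\ref{thm:six} has no dense family of $e$ edges for any $3\leq e\leq11$.
\end{theorem}

Any $e$ edges through a common pair of vertices form a dense family, so $f_r(n,(r-2)e+3,e)\leq(e-1)\binom n2$. Hence the exponent in both theorems is optimal.

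\begin{corollary}
We have $f_r(n,6r-9,6)=n^{2-o(1)}$ for every $r\geq3$, and $f_3(n,e+3,e)=n^{2-o(1)}$ for every $3\leq e\leq11$.
\end{corollary}

F\"uredi and Ruszink\'o were motivated by superimposed codes. A hypergraph is \emph{$t$-union-free} if different families of at most $t$ edges have different unions. They obtained $r$-union-free $r$-uniform hypergraphs with $n^{2-o(1)}$ edges for $r\geq4$, but only $\Omega(n^{5/3})$ edges for $r=3$, against an upper bound of $\Oh(n^2)$~\cite{FR13}. Theorem~\ref{thm:six} determines the remaining exponent.

\begin{corollary}\label{cor:union}
There are $3$-union-free triple systems with $n$ vertices and $n^{2-o(1)}$ edges.
\end{corollary}

Finally, we answer Question~\ref{q:girth}.

\begin{theorem}\label{thm:girth}
For every $r\geq3$, there is an $r$-uniform hypergraph of girth at least five with at most $n$ vertices and at least $n^{3/2}/2^{\Oh(\sqrt{\log n})}$ edges.
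\end{theorem}

This exponent is optimal too. Selecting one pair from each edge gives a graph with the same number of edges and no $4$-cycle, and such a graph has $\Oh(n^{3/2})$ edges.

We do not address the upper bound in~\eqref{eq:conjecture}. Our results also leave its lower bound open for $r=3$, $e\geq12$ and for $r\geq4$, $e\geq9$.

\paragraph{Techniques.}
In the constructions of~\cite{RS78,EFR86}, an edge has the vertices $x+\lambda_1a,\ldots,x+\lambda_ra$, where the \emph{label} $a$ comes from a Behrend set. A cycle gives a linear equation on the labels. Behrend's argument applies when this equation expresses one label as a convex combination of the others. For a rainbow $4$-cycle, this depends on the order of the $\lambda_i$'s, and no order suits all cycles. We therefore take the $\lambda_i$'s from a number field whose real embeddings order them in all the ways we need.

To exclude $4$-cycles that repeat a color, we replace $a$ by $(a,a^2)$. This reduces them to equations in three variables. The combination of a parabola with a Behrend set is due to Ruzsa~\cite{Ruzsa93}.

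Grids need a new idea. In a grid on three colors, the labels of the rows and the labels of the columns have the same sum and the same sum of squares. If their sums of cubes were also equal, the grid would collapse to a triangle. Storing $a^3$ in a separate coordinate would enforce this, but it would square the number of vertices. Instead, we split the label into many short blocks, and add the cube of each block to the coordinate that already stores the \emph{next} block. Only one short coordinate is added in total. We then analyze a family of edges at the first block where their labels differ. The cubes have not yet disturbed that coordinate, and the next coordinate supplies the missing equation.

\section{Behrend partitions over a number field}\label{se:behrend}

In this section, we construct the set of labels used in all our hypergraphs. We begin with the coefficients $\lambda_i$.

By the prime number theorem, for some $T$ the interval $[T,2T]$ contains $2r$ distinct primes $p_1,\ldots,p_r,p_1',\ldots,p_r'$. Let $\KK$ be the field generated over $\mathbb{Q}$ by their square roots, and let $\OK$ be its ring of integers. The field $\KK$ has degree $D=4^r$. Its $D$ embeddings are all real, and they choose the signs of the $2r$ square roots independently. We set
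$$\lambda_i=\sqrt{p_i}+2\sqrt{p_i'}\in\OK\qquad\text{for } i\in[r].$$

\begin{proposition}\label{prop:order}
For any distinct $i_1,\ldots,i_\ell\in[r]$ with $\ell\leq4$, there is an embedding $\sigma:\KK\to\mathbb{R}$ such that $\sigma(\lambda_{i_1})<\cdots<\sigma(\lambda_{i_\ell})$.
\end{proposition}
\begin{proof}
For the signs $(-,-)$, $(+,-)$, $(-,+)$ and $(+,+)$, the number $(\pm\sqrt{p_i}\pm2\sqrt{p_i'})/\sqrt T$ lies in $(-\infty,-3]$, $(-2,0)$, $(0,2)$ and $[3,\infty)$, respectively. Use the $j$-th pair of signs for the index $i_j$.
\end{proof}

\begin{definition}
An equation $\sum_{j=1}^\ell c_ju_j=0$ with $\ell\geq2$ and nonzero coefficients $c_j\in\OK$ is \emph{convex} if $\sum_jc_j=0$ and, for some embedding $\sigma$, all but one of the numbers $\sigma(c_j)$ have the same sign.
\end{definition}

Let $\cE$ be the following finite set of equations. For every $\ell\in\{2,3,4\}$ and all distinct $i_1,\ldots,i_\ell\in[r]$, with $i_0=i_\ell$, it contains
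\begin{equation}\label{eq:cycle}
\sum_{j=1}^{\ell}(\lambda_{i_j}-\lambda_{i_{j-1}})u_j=0.
\end{equation}
For all distinct $i,j,k\in[r]$, it contains
\begin{equation}\label{eq:extra}
(\lambda_j-\lambda_k)u_1+(2\lambda_i-\lambda_j-\lambda_k)u_2+2(\lambda_k-\lambda_i)u_3=0.
\end{equation}
It also contains $u_1-u_2=0$. All these equations are convex by Proposition~\ref{prop:order}. In~\eqref{eq:cycle}, an embedding that orders $\lambda_{i_1},\ldots,\lambda_{i_\ell}$ increasingly makes only the first coefficient negative. In~\eqref{eq:extra}, an embedding that orders $\lambda_i,\lambda_j,\lambda_k$ increasingly makes only the last coefficient positive.

We now partition a large set into few classes without nonconstant solutions. The squared norm is computed in $\OK$, so each class lies on a sphere under every embedding, and each equation can use its own embedding.

\begin{theorem}[cf.~\cite{Behrend46,DGS20}]\label{thm:behrend}
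For every sufficiently large $N$, there are a finite field $\FF$ of characteristic greater than $3$, a ring homomorphism $\OK\to\FF$, and a set $A\subseteq\FF$ such that
$$N/2^{\Oh(\sqrt{\log N})}\leq|A|\leq|\FF|\leq N,$$
and every solution $u_1,\ldots,u_\ell\in A$ of an equation from $\cE$ satisfies $u_1=\cdots=u_\ell$.
\end{theorem}
\begin{proof}
Choose a prime $p$ between $2^{\sqrt{\log N}}$ and $2\cdot2^{\sqrt{\log N}}$, and a prime ideal $\pp$ of $\OK$ containing $p$. The field $\OK/\pp$ has $P$ elements, where $p\leq P\leq p^D$. Let $m=\lfloor\log N/\log P\rfloor$, so that $1\leq m\leq\sqrt{\log N}$. Let $\FF$ be the extension of $\OK/\pp$ of degree $m$. Then $N/P\leq|\FF|\leq N$. We identify $\FF$ with $(\OK/\pp)^m$ as a vector space over $\OK/\pp$.

Fix an integral basis $\omega_1,\ldots,\omega_D$ of $\OK$. For a positive integer $M$, let
$$B=\Big\{\sum_{t=1}^D b_t\omega_t: b_t\in\{0,\ldots,M-1\}\Big\}.$$
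There is a constant $C$, independent of $M$, such that $|\sigma(\sum_jc_ju_j)|\leq CM$ for every equation from $\cE$, every embedding $\sigma$ and all $u_j\in B$. Set $M=\lfloor P^{1/D}/(2C)\rfloor$. The field norm of $\sum_jc_ju_j$ then has absolute value at most $(CM)^D<P$. The norm of a nonzero element of $\pp$ is a nonzero multiple of $P$. Hence $\sum_jc_ju_j\in\pp$ implies $\sum_jc_ju_j=0$.

Applying this in each coordinate, we see that vectors from $B^m$ whose reductions satisfy an equation from $\cE$ in $\FF$ already satisfy it in $\OK^m$. The equation $u_1-u_2=0$ shows in particular that reduction modulo $\pp$ is injective on $B^m$. Moreover, $|B^m|=M^{Dm}=|\FF|/2^{\Oh(m)}$.

Partition $B^m$ by assigning the vector $(u^{(1)},\ldots,u^{(m)})$ to the class indexed by $\sum_s(u^{(s)})^2\in\OK$. The coordinates of this index in the integral basis are $\Oh(mM^2)$. Thus the number of classes is $\Oh(m^DP^2)=2^{\Oh(\sqrt{\log N})}$. Let $A$ be the reduction of a largest class. It has the required size.

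Consider a solution in $A$ of an equation from $\cE$, and lift it to a solution $u_1,\ldots,u_\ell$ in the chosen class. Let $\sigma$ be an embedding witnessing that the equation is convex. The vectors $\sigma(u_1),\ldots,\sigma(u_\ell)\in\mathbb{R}^m$ have the same Euclidean norm, and one of them is a convex combination of the others with positive weights. As the Euclidean ball is strictly convex, they are all equal. Since $\sigma$ is injective, $u_1=\cdots=u_\ell$.
\end{proof}

From now on, $\FF$ and $A$ are given by Theorem~\ref{thm:behrend}, for a value of $N$ specified in each construction. We also write $\lambda_i$ for the image of $\lambda_i$ in $\FF$. These images are pairwise distinct, because $|A|\geq2$ and~\eqref{eq:cycle} with $\ell=2$ has only constant solutions.

The \emph{base hypergraph} $\cB$ has the vertex set $[r]\times\FF$, where $(i,u)$ has color $i$. Its edges are
$$b(x,a)=\{(i,x+\lambda_ia):i\in[r]\}\qquad\text{for } x\in\FF,\ a\in A.$$
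Any two vertices of $b(x,a)$ determine $x$ and $a$, and we call $a$ the \emph{label} of the edge. Two edges with a common vertex and the same label are equal.

\begin{lemma}\label{le:rainbow}
Let $\ell\in\{2,3,4\}$, and let $s_1,\ldots,s_\ell$ be edges of $\cB$, not necessarily distinct. Suppose that $s_j$ and $s_{j+1}$ share a vertex of color $i_j$ for every $j$ modulo $\ell$, where $i_1,\ldots,i_\ell$ are distinct. Then $s_1=\cdots=s_\ell$.
\end{lemma}
\begin{proof}
Write $s_j=b(x_j,a_j)$. Adding the equalities $x_j+\lambda_{i_j}a_j=x_{j+1}+\lambda_{i_j}a_{j+1}$ shows that $a_1,\ldots,a_\ell$ satisfy~\eqref{eq:cycle}. Hence the labels are equal, and so are the edges.
\end{proof}

The next lemma shows that a grid in $\cB$ collapses once its labels satisfy three additional equations.

\begin{lemma}\label{le:collapse}
Let $R_1,R_2,R_3$ and $C_1,C_2,C_3$ be edges of $\cB$, not necessarily distinct, with labels $a_1,a_2,a_3$ and $a_1',a_2',a_3'$, respectively. Suppose that:
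\begin{enumerate}
\item for all $i,j\in[3]$, the edges $R_i$ and $C_j$ share a vertex of color $c_{ij}$, and for every $i$ the colors $c_{i1},c_{i2},c_{i3}$ are distinct;
\item $\sum_ia_i^t=\sum_i(a_i')^t$ for every $t\in\{1,2,3\}$.
\end{enumerate}
Then all six edges are equal.
\end{lemma}
\begin{proof}
The characteristic of $\FF$ exceeds $3$, so by Newton's identities the two triples of labels are equal as multisets. Reorder the $C_j$'s so that $a_i=a_i'$ for every $i$. As $R_i$ and $C_i$ share a vertex, $R_i=C_i$.

Suppose that $R_1,R_2,R_3$ are not all equal. Then one of them, say $R_1$, differs from both others. The pairs $(R_1,R_2)$, $(R_2,R_3)$ and $(R_1,R_3)$ share vertices of colors $c_{12}$, $c_{23}$ and $c_{13}$, and $c_{12}\neq c_{13}$. If $c_{23}=c_{12}$, then $R_1$ and $R_3$ share two vertices, so $R_1=R_3$. Symmetrically, $c_{23}=c_{13}$ gives $R_1=R_2$. Otherwise the three colors are distinct, and Lemma~\ref{le:rainbow} gives $R_1=R_2=R_3$. Each case is a contradiction.
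\end{proof}

\section{Excluding dense families of at most six edges}\label{se:six}

In this section, we prove Theorem~\ref{thm:six} and Corollary~\ref{cor:union}. Apply Theorem~\ref{thm:behrend} with $N=2^{\lceil(\log n)^{2/3}\rceil}$, and let $q=|\FF|$. Let $L$ be the largest integer with $rq^{L+1}\leq n$, so that $L=\Theta((\log n)^{1/3})$. For $a\in A^L$, define two vectors in $\FF^{L+1}$:
$$\iota(a)=(a_1,\ldots,a_L,0),\qquad\kappa(a)=(0,a_1^3,\ldots,a_L^3).$$
The hypergraph $\cH$ has the vertex set $[r]\times\FF^{L+1}$, where $(i,v)$ has color $i$. Its edges are
$$E(x,a)=\big\{\big(i,\;x+\lambda_i\iota(a)+\lambda_i^2\kappa(a)\big):i\in[r]\big\}\qquad\text{for } x\in\FF^{L+1},\ a\in A^L.$$
Three values determine a polynomial of degree at most two, so an edge determines $x$ and its \emph{label} $a$. As $q^{L+1}>n/(rq)$, the number of edges is
$$q^{L+1}|A|^L\geq\frac{q^{2L+1}}{2^{\Oh(L\sqrt{\log N})}}\geq\frac{n^2}{r^2q^3\cdot2^{\Oh(L\sqrt{\log N})}}=\frac{n^2}{2^{\Oh((\log n)^{2/3})}}.$$

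We study families of edges of $\cH$ by mapping them to $\cB$. Let $\cF$ be a family in which some two distinct edges intersect. These two edges have different labels. Let $k\in[L]$ be the first coordinate in which the labels of the edges of $\cF$ are not all equal. The $k$-th coordinate of $\kappa(a)$ is $a_{k-1}^3$, or $0$ if $k=1$. It therefore has the same value $\theta$ for all edges of $\cF$.

\begin{definition}
The \emph{shadow} of a vertex $(i,v)$ spanned by $\cF$ is the vertex $(i,v_k-\lambda_i^2\theta)$ of $\cB$. The shadow of an edge $E(x,a)\in\cF$ is the edge $b(x_k,a_k)$ of $\cB$.
\end{definition}

The shadow of an edge consists of the shadows of its vertices. Thus, edges that share a vertex of color $i$ have shadows that share a vertex of color $i$. By the choice of $k$,
\begin{equation}\label{eq:nonconstant}
\text{the shadows of the edges of $\cF$ are not all equal.}
\end{equation}

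\begin{lemma}\label{le:H-rainbow}
The hypergraph $\cH$ is linear, and has no triangle and no rainbow $4$-cycle.
\end{lemma}
\begin{proof}
Let $\cF$ consist of the edges of a rainbow cycle of length $2$, $3$ or $4$. By Lemma~\ref{le:rainbow} their shadows are equal, contradicting~\eqref{eq:nonconstant}.
\end{proof}

We call integer weights $w:\cF\to\mathbb{Z}$ \emph{balanced} if there are three colors such that, for every vertex of one of these colors, the edges of $\cF$ containing it have total weight zero. The following lemma is the reason for adding the cubes.

\begin{lemma}\label{le:moments}
Let $w$ be balanced, and let $a_k(E)$ denote the label of the shadow of $E\in\cF$. Then
$$\sum_{E\in\cF}w(E)\,a_k(E)^t=0\qquad\text{for } t\in\{1,2,3\}.$$
\end{lemma}
\begin{proof}
Let $i$ be one of the three colors. If a quantity $\varphi(E)\in\FF$ depends only on the vertex of color $i$ in $E$, then grouping the edges by this vertex gives $\sum_Ew(E)\varphi(E)=0$. For $E=E(x,a)$ with the vertex $(i,v)$, we apply this to the three quantities
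$$v_k-\lambda_i^2\theta=x_k+\lambda_ia_k,\qquad(x_k+\lambda_ia_k)^2,\qquad v_{k+1}=x_{k+1}+\lambda_i\iota(a)_{k+1}+\lambda_i^2a_k^3.$$
Each weighted sum is the value at $\lambda_i$ of a polynomial of degree at most two whose coefficients do not depend on $i$. Each of these polynomials has three distinct roots, so it is zero. The linear coefficient of the first is $\sum_Ew(E)a_k(E)$. The quadratic coefficients of the second and the third are $\sum_Ew(E)a_k(E)^2$ and $\sum_Ew(E)a_k(E)^3$.
\end{proof}

It remains to show that a small dense family must be a grid on three colors. For this we use Mantel's theorem.

\begin{fact}[Mantel]\label{fact:mantel}
A triangle-free graph on $e$ vertices has at most $\lfloor e^2/4\rfloor$ edges, with equality only for $K_{\lfloor e/2\rfloor,\lceil e/2\rceil}$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
Suppose that $\cF$ is a dense family of $e\in\{3,4,5,6\}$ edges of $\cH$. Let $d(v)$ be the number of edges of $\cF$ containing $v$. Summing over the vertices spanned by $\cF$, we get
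$$\sum_v(d(v)-1)\geq re-(r-2)e-3=2e-3.$$
We define a graph $\Gamma$ whose nodes are the edges of $\cF$. For every $v$ with $d(v)\geq2$, we connect the nodes containing $v$ by a star. As $\cH$ is linear, two nodes containing $v$ cannot be joined by the star of another vertex. Hence $\Gamma$ is a simple graph with at least $2e-3$ edges. A triangle in $\Gamma$ cannot use two edges of one star, so it would give a triangle in $\cH$. Thus $\Gamma$ is triangle-free. By Fact~\ref{fact:mantel}, $e=6$ and $\Gamma=K_{3,3}$.

Next, we show that $d(v)\leq2$ for every $v$. Otherwise, the star of $v$ has a center $E$ and two leaves $E',E''$. Take another node $E'''$ on the same side of $\Gamma$ as $E$. It is not adjacent to $E$, so $v\notin E'''$. It meets both $E'$ and $E''$, whose only common vertex is $v$. Then $E',E'',E'''$ form a triangle in $\cH$, a contradiction.

Call the nodes on one side of $\Gamma$ rows, and those on the other side columns. Each row meets each column, and the nine intersection points are distinct. Let $c_{ij}$ be the color of the vertex shared by the $i$-th row and the $j$-th column. No color repeats in a row or a column of the matrix $(c_{ij})$.

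Each of the nine $2\times2$ submatrices corresponds to a $4$-cycle, so by Lemma~\ref{le:H-rainbow} it contains a pair of equal entries. A pair of equal entries lies in exactly one such submatrix, so there are at least nine pairs of equal entries. A color that occurs $t\in\{1,2,3\}$ times contributes $\binom t2\leq t$ pairs, with equality only for $t=3$. Since the matrix has nine entries, exactly three colors occur, each once in every row and once in every column.

Consequently, every vertex of one of these colors that is spanned by $\cF$ lies in exactly one row and exactly one column. Giving weight $1$ to the rows and weight $-1$ to the columns is therefore balanced. By Lemma~\ref{le:moments}, the shadows of the rows and columns satisfy both assumptions of Lemma~\ref{le:collapse}. Hence they are all equal, contradicting~\eqref{eq:nonconstant}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:union}]
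We argue as in~\cite{FR13}. Let $r=3$, and suppose that two different families $\cF,\cF'$ of at most three edges of $\cH$ have the same union. Without loss of generality, there is an edge $E\in\cF\setminus\cF'$. By linearity, $\cF'$ consists of three edges, each containing a different vertex of $E$. They are pairwise disjoint, since $\cH$ has no triangle. Thus the union has nine vertices, and $\cF$ also consists of three disjoint edges. The edges of $\cF'$ meet $E$ and differ from it, so none of them is in $\cF$. Then $\cF\cup\cF'$ is a dense family of six edges, a contradiction.
\end{proof}

\section{Excluding dense families of at most eleven triples}\label{se:eleven}

In this section, we prove Theorem~\ref{thm:eleven}. Let $r=3$, and suppose that $\cH$ has a dense family of at most $11$ edges. Let $\cF$ be such a family with the smallest number $e$ of edges. By Theorem~\ref{thm:six}, $e\geq7$.

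After deleting any edge from $\cF$, the remaining family is not dense, so it still spans at least $e+3$ vertices. Hence $\cF$ spans exactly $e+3$ vertices, and each of them has degree at least $2$ in $\cF$. Let $X,Y,Z$ be the color classes of these vertices, with $|X|\geq|Y|\geq|Z|$. Each class has at most $\lfloor e/2\rfloor$ vertices. This rules out $e=7$, and leaves the following possibilities:
\begin{center}
\begin{tabular}{c|ccccc}
$e$ & $8$ & $9$ & $10$ & $10$ & $11$\\\hline
$(|X|,|Y|,|Z|)$ & $(4,4,3)$ & $(4,4,4)$ & $(5,5,3)$ & $(5,4,4)$ & $(5,5,4)$
\end{tabular}
\end{center}

We represent $\cF$ by a bipartite graph $G_{XY}$ on $X\cup Y$, in which a triple $\{x,y,z\}$ becomes an edge $xy$ with the \emph{tag} $z$. The graph $G_{YZ}$, with tags from $X$, is defined in the same way. As $\cH$ is linear and has no triangle, these graphs are simple, and the edges with any given tag form an induced matching. In other words,
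\begin{equation}\label{eq:tags}
\text{on a path with at most three edges, all tags are different.}
\end{equation}
Three of the five possibilities are excluded by this property alone.

\begin{lemma}\label{le:easy-cases}
The sizes $(4,4,3)$, $(5,5,3)$ and $(5,5,4)$ are impossible.
\end{lemma}
\begin{proof}
In the first two cases, $G_{XY}$ is $2$-regular and there are three tags. By~\eqref{eq:tags}, the tags repeat with period exactly three along every cycle. Hence $e$ is divisible by $3$, whereas $e\in\{8,10\}$.

In the third case, $G_{XY}$ has one vertex $x^*\in X$ and one vertex $y^*\in Y$ of degree $3$, and all other degrees are $2$. There are four tags. The edges at $x^*$ use three of them, so by~\eqref{eq:tags} every other edge at a neighbor of $x^*$ has the fourth tag. Thus the neighbors of $x^*$ have degree $2$, and their second edges have a common tag. The same holds for $y^*$.

Let $y_1,y_2,y_3$ be the neighbors of $x^*$, and let $x_iy_i$ be their second edges. These edges form a matching, so we can write $X=\{x^*,x_1,x_2,x_3,x_4\}$ and $Y=\{y^*,y_1,y_2,y_3,y_4\}$. The only possible neighbors of $x_4$ are $y^*$ and $y_4$, so it is adjacent to both. Without loss of generality, the other neighbors of $y^*$ are $x_1$ and $x_2$. Then the second neighbor of $x_3$ is $y_4$.

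The edges $x_4y_4$ and $x_1y_1$ are second edges at neighbors of $y^*$, so they have the same tag. This is also the tag of $x_3y_3$. The path $y_3,x_3,y_4,x_4$ now violates~\eqref{eq:tags}.
\end{proof}

For the other two possibilities we use shadows. Let $(\gamma_1,\gamma_2,\gamma_3)=(\lambda_2-\lambda_3,\lambda_3-\lambda_1,\lambda_1-\lambda_2)$. If a vertex $v$ has the shadow $(i,u)$, we define its \emph{value} as $\hat v=\gamma_iu$. Since $\sum_i\gamma_i=\sum_i\gamma_i\lambda_i=0$, we have
\begin{equation}\label{eq:values}
\hat x+\hat y+\hat z=0\qquad\text{for every } \{x,y,z\}\in\cF.
\end{equation}
As $\gamma_i\neq0$, vertices with the same color and the same value have the same shadow.

\begin{lemma}\label{le:nine}
The sizes $(4,4,4)$ are impossible.
\end{lemma}
\begin{proof}
The degrees in $Z$ are $3,2,2,2$. Let $z_0$ have degree $3$, and let $x_1y_1,x_2y_2,x_3y_3$ be the induced matching with the tag $z_0$. Let $x_0$ and $y_0$ be the remaining vertices of $X$ and $Y$. All degrees are at least $2$, so $G_{XY}$ also contains $x_iy_0$ and $x_0y_i$ for every $i\in[3]$. This accounts for all nine edges.

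Each of the other three tags appears on two disjoint edges $x_iy_0$ and $x_0y_j$, where $j\neq i$ by~\eqref{eq:tags}. The map $i\mapsto j$ is a permutation of $[3]$ without fixed points. After renaming, and reading $i+1$ cyclically in $[3]$, the family $\cF$ consists of
$$\{x_i,y_i,z_0\},\qquad\{x_i,y_0,z_i\},\qquad\{x_0,y_{i+1},z_i\}\qquad\text{for } i\in[3].$$
By~\eqref{eq:values}, $\hat y_i+\hat y_{i+1}=\hat y_0-\hat x_0-\hat z_0$ for every $i\in[3]$. Hence $\hat y_1=\hat y_2=\hat y_3$. Using~\eqref{eq:values} again, we get $\hat x_1=\hat x_2=\hat x_3$ and $\hat z_1=\hat z_2=\hat z_3$.

Therefore the shadows of the three displayed edges do not depend on $i$. The three pairs of these shadows share vertices of three different colors. By Lemma~\ref{le:rainbow} they are equal, contradicting~\eqref{eq:nonconstant}.
\end{proof}

\begin{lemma}\label{le:ten}
The sizes $(5,4,4)$ are impossible.
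\end{lemma}
\begin{proof}
We work in $G_{YZ}$. Every tag appears exactly twice, and we call two edges with the same tag \emph{partners}. If $yz$ and $y'z'$ are partners, then $yz'$ and $y'z$ are not edges. Hence no vertex has degree $4$, and $Y$ contains exactly two vertices $y_1,y_2$ of degree $3$.

For $i\in\{1,2\}$, let $z_i$ be the only vertex of $Z$ not adjacent to $y_i$. The partners of the three edges at $y_i$ all contain $z_i$. Thus $y_i$ is the only vertex of $Y$ not adjacent to $z_i$, and so $z_1\neq z_2$. Denote the remaining vertices by $y_3,y_4,z_3,z_4$. The ten edges are $y_1z_2$, $y_2z_1$, and $y_iz_j$, $y_jz_i$ for $i\in\{1,2\}$ and $j\in\{3,4\}$.

The partner of $y_1z_2$ must be $y_2z_1$. After possibly swapping $y_3$ and $y_4$, the partner of $y_1z_j$ is $y_jz_1$ for $j\in\{3,4\}$. If $y_2z_3$ and $y_3z_2$ were partners, the six edges $y_iz_j$ with distinct $i,j\in[3]$ would give a dense family. So the partners are as in the columns of the following table, in which we also assign a weight to each edge:
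\begin{center}
\begin{tabular}{c|c|c|c|c}
$y_1z_2:\ 2$ & $y_3z_1:\ 1$ & $y_4z_1:\ 1$ & $y_2z_3:\ 1$ & $y_2z_4:\ 1$\\
$y_2z_1:\ -2$ & $y_1z_3:\ -1$ & $y_1z_4:\ -1$ & $y_4z_2:\ -1$ & $y_3z_2:\ -1$
\end{tabular}
\end{center}
The weights sum to zero in each column, at each $y_i$ and at each $z_i$, so they are balanced.

By~\eqref{eq:values}, partners have the same sum $\hat y+\hat z$. The first three columns show that $\hat y_j-\hat z_j$ does not depend on $j$. The fourth gives $\hat y_2+\hat z_3=\hat y_4+\hat z_2$, so $\hat y_3=\hat y_4$ and $\hat z_3=\hat z_4$. Thus, replacing the index $4$ by $3$ in an edge does not change its shadow.

For distinct $i,j\in[3]$, let $s_{ij}$ be the shadow of the triple represented by $y_iz_j$. These are all the shadows of the edges of $\cF$. We take $s_{12},s_{23},s_{31}$ as rows, and $s_{21},s_{32},s_{13}$ as columns. If $\{i,j,l\}=[3]$, then the row $s_{ij}$ shares vertices with the three columns $s_{ji}$, $s_{il}$ and $s_{lj}$, of the colors of $X$, $Y$ and $Z$, respectively. For the first of these we use $\hat y_i+\hat z_j=\hat y_j+\hat z_i$ and~\eqref{eq:values}.

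After replacing $4$ by $3$, every row has total weight $2$ and every column has total weight $-2$. As $2\neq0$ in $\FF$, Lemma~\ref{le:moments} gives the second assumption of Lemma~\ref{le:collapse}. Hence all shadows are equal, contradicting~\eqref{eq:nonconstant}.
\end{proof}

Lemmas~\ref{le:easy-cases}, \ref{le:nine} and~\ref{le:ten} cover all possibilities, which proves Theorem~\ref{thm:eleven}.

We end the section by showing that $\cH$ cannot serve for every $e$. Write $\lambda_i\iota(a)+\lambda_i^2\kappa(a)=\sum_{k=1}^Lg_{i,k}(a_k)$, where $g_{i,k}:\FF\to\FF^{L+1}$ collects the terms that depend on $a_k$. Let $a_1,a_2,a_3$ range over $3$, $3$ and $2$ elements of $A$, fix the other coordinates of $a$, and set $x=-\sum_{i=1}^3g_{i,i}(a_i)$. The vertex of color $i$ in $E(x,a)$ then does not depend on $a_i$. We obtain $18$ triples on at most $6+6+9=21$ vertices, which is a dense family.

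\section{Hypergraphs of girth five}\label{se:girth}

In this section, we prove Theorem~\ref{thm:girth}. Apply Theorem~\ref{thm:behrend} with $N=\lfloor\sqrt{n/r}\rfloor$. The hypergraph $\cG$ has the vertex set $[r]\times\FF\times\FF$, colored by the first coordinate. Its edges are
$$Q(x,y,a)=\{(i,\;x+\lambda_ia,\;y+\lambda_ia^2):i\in[r]\}\qquad\text{for } x,y\in\FF,\ a\in A.$$
Any two vertices of an edge determine $x$, $y$ and the label $a$. Thus $\cG$ has at most $n$ vertices and $|\FF|^2|A|\geq n^{3/2}/2^{\Oh(\sqrt{\log n})}$ edges. As before, distinct edges with a common vertex have different labels.

\begin{lemma}
The hypergraph $\cG$ has no cycle of length $2$, $3$ or $4$.
\end{lemma}
\begin{proof}
Consider such a cycle, with edges $Q(x_j,y_j,a_j)$ and with vertices of colors $i_j$. Consecutive labels are different. If the cycle is rainbow, then Lemma~\ref{le:rainbow} applied to the edges $b(x_j,a_j)$ shows that all labels are equal, a contradiction.

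Otherwise, the cycle has length $4$ and two opposite vertices have the same color. After rotating the cycle, its colors are $(i_1,i_2,i_3,i_4)=(j,i,k,i)$, where $j,k\neq i$. Let $\alpha=\lambda_j-\lambda_i$ and $\beta=\lambda_k-\lambda_i$, both nonzero in $\FF$. Adding the equalities given by the four common vertices, separately in each coordinate, we get
$$\alpha(a_1-a_2)=\beta(a_4-a_3),\qquad\alpha(a_1^2-a_2^2)=\beta(a_4^2-a_3^2).$$
Both sides of the first equality are nonzero. Dividing the second by the first gives $a_1+a_2=a_3+a_4$. Substituting $a_4=a_1+a_2-a_3$ into the first equality, we obtain
$$(\alpha-\beta)a_1-(\alpha+\beta)a_2+2\beta a_3=0.$$
If $j=k$, this reads $2\beta(a_3-a_2)=0$, so $a_2=a_3$. If $j\neq k$, it is equation~\eqref{eq:extra}, so $a_1=a_2=a_3$ by Theorem~\ref{thm:behrend}. In both cases two consecutive labels are equal, a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:girth}.

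\begin{thebibliography}{99}

\bibitem{AS06}
N.~Alon and A.~Shapira.
On an extremal hypergraph problem of Brown, Erd\H{o}s and S\'os.
\emph{Combinatorica}, 26:627--645, 2006.

\bibitem{Behrend46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Natl. Acad. Sci. USA}, 32:331--332, 1946.

\bibitem{BES73}
W.~G. Brown, P.~Erd\H{o}s, and V.~T. S\'os.
Some extremal problems on $r$-graphs.
In \emph{New Directions in the Theory of Graphs}, pages 53--63. Academic Press, 1973.

\bibitem{CFSZ21}
D.~Conlon, J.~Fox, B.~Sudakov, and Y.~Zhao.
The regularity method for graphs with few 4-cycles.
\emph{J. London Math. Soc.}, 104, 2021.

\bibitem{DGS20}
B.~Dudek, P.~Gawrychowski, and T.~Starikovskaya.
Equivalences between non-trivial variants of 3LDT and Conv3LDT.
Preliminary version in \emph{STOC 2020}, pages 974--981.

\bibitem{EFR86}
P.~Erd\H{o}s, P.~Frankl, and V.~R\"odl.
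The asymptotic number of graphs not containing a fixed subgraph and a problem for hypergraphs having no exponent.
\emph{Graphs Combin.}, 2:113--121, 1986.

\bibitem{FR13}
Z.~F\"uredi and M.~Ruszink\'o.
Uniform hypergraphs containing no grids.
\emph{Adv. Math.}, 240:302--324, 2013.

\bibitem{GeS21}
G.~Ge and C.~Shangguan.
Sparse hypergraphs: new bounds and constructions.
\emph{J. Combin. Theory Ser. B}, 147:96--132, 2021.

\bibitem{GiS22}
L.~Gishboliner and A.~Shapira.
Constructing dense grid-free linear 3-graphs.
\emph{Proc. Amer. Math. Soc.}, 150:69--74, 2022.

\bibitem{HTT24}
K.~Haymaker, M.~Tait, and C.~Timmons.
Hypergraphs of girth 5 and 6 and coding theory.
arXiv preprint, 2024.

\bibitem{JMMS25}
O.~Janzer, A.~Methuku, A.~Milojevi\'c, and B.~Sudakov.
Power saving for the Brown--Erd\H{o}s--S\'os problem.
\emph{Discrete Analysis}, 2025.

\bibitem{JinX23}
C.~Jin and Y.~Xu.
Removing additive structure in 3SUM-based reductions.
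In \emph{STOC 2023}, pages 405--418.

\bibitem{LV03}
F.~Lazebnik and J.~Verstra\"ete.
On hypergraphs of girth five.
\emph{Electron. J. Combin.}, 10:R25, 2003.

\bibitem{RRSWZ21}
J.~Radoszewski, W.~Rytter, J.~Straszy\'nski, T.~Wale\'n, and W.~Zuba.
Hardness of detecting Abelian and additive square factors in strings.
arXiv:2107.09206, 2021.

\bibitem{Ruzsa93}
I.~Z. Ruzsa.
Solving a linear equation in a set of integers I.
\emph{Acta Arith.}, 65:259--282, 1993.

\bibitem{RS78}
I.~Z. Ruzsa and E.~Szemer\'edi.
Triple systems with no six points carrying three triangles.
In \emph{Combinatorics (Keszthely, 1976)}, Colloq. Math. Soc. J\'anos Bolyai 18, pages 939--945, 1978.

\bibitem{ST20}
C.~Shangguan and I.~Tamo.
Sparse hypergraphs with applications to coding theory.
\emph{SIAM J. Discrete Math.}, 34, 2020.

\bibitem{TV15}
C.~Timmons and J.~Verstra\"ete.
A counterexample to sparse removal.
\emph{European J. Combin.}, 44:77--86, 2015.

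\bibitem{WZG}
X.~Wei, X.~Zhang, and G.~Ge.
Separating hash families with large universe.
arXiv preprint, 2023.

\end{thebibliography}

\end{document}
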